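\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Dc{{\mathcal D}}
\def\Jc{{\mathcal J}}
\def\Nc{{\mathcal N}}
\def\Wc{{\mathcal W}}
\def\Cyl{{\mathcal C}}
\def\eps{\varepsilon}
\def\ebf{\mathbf{e}}
\def\Pr{\textup{P}}
\DeclareMathOperator{\E}{E}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{keywords}{Keywords}

\begin{document}

\title{H\"older regularity of the asymptotic shape in first-passage percolation on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Shape Theorem describes first-passage growth, on the lattice as well as on its cone-like subgraphs, by a convex set about which it gives little further information. We prove that in two dimensions the boundary of this set is a curve of class $C^{1,1/32}$. The result covers every continuous weight distribution with an exponential moment, and also distributions with atoms, provided that the atom at the minimum is subcritical. We deduce that the extreme points of the shape have positive Hausdorff dimension, and that all Busemann functions are linear up to a polynomially smaller error. We also show that point-to-point geodesics have wandering exponent at least $0.34$ in every direction, which goes past the bound $1/3$ of Licea, Newman and Piza. No unproven property of the shape is assumed.

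\begin{keywords}
First-passage percolation, shape theorem, regularity, Busemann functions, wandering exponent.
\end{keywords}
\end{abstract}

\section{Introduction}

First-passage percolation was proposed by Hammersley and Welsh~\cite{HW65} as a model of spread through a random medium. Its law of large numbers is the Shape Theorem~\cite{CD81,Kes86}: the region reached by time $t$, scaled down by $t$, approaches a deterministic convex set. Ahlberg~\cite{Ahl15} showed that the same set governs growth on cone-like subgraphs, where the limit is its intersection with the cone. These theorems rest on subadditivity, which says nothing about the boundary of the limit. Indeed, for stationary weights any symmetric convex body can occur~\cite{HM95}.

For independent weights the boundary is expected to be smooth. What one needs in order to study fluctuations and geodesics is a \emph{quantitative} form of smoothness, namely a bound on the price that a path pays for changing its direction by a small angle. Bounds of this kind have long been used as hypotheses, see~\cite{ADH17}. The aim of this paper is to prove one.

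Even qualitative results are recent. Auffinger and Damron~\cite{AD13} proved differentiability at the ends of the flat edge created by a large atom. Bakhtin and Dow~\cite{BD} proved differentiability for models in continuous space, where the environment can be sheared. On the square lattice, a preprint of OpenAI~\cite{OAI26} establishes differentiability for Gamma weights and strict convexity for exponential weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen~\cite{JRS26a} adapted the differentiability argument to the corner growth model with general weights, and further improvements of~\cite{OAI26} are mentioned in~\cite[Section~1.4]{JRS26b}. We know of no earlier modulus of continuity for the normal of the lattice shape.
\\

Assign i.i.d.\ non-negative weights $\tau=(\tau_e)$ to the nearest-neighbour edges of $\Z^2$. For a path $\Gamma$ let $T(\Gamma)$ be the sum of its weights, and let
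$$
T(x,y):=\inf\big\{T(\Gamma):\Gamma\text{ is a path from }x\text{ to }y\big\}.
$$
A self-avoiding path attaining the infimum is a \emph{geodesic}. Let $b$ be the minimum of the support of $\tau_e$, and $\vec p_c$ the threshold for oriented bond percolation on $\Z^2$. \emph{Throughout the paper we assume that}
\be\label{eq:A}
\E[e^{c\tau_e}]<\infty\text{ for some }c>0,\qquad\Pr(\tau_e=0)<1/2,\qquad\Pr(\tau_e=b)<\vec p_c.
\ee
The last two conditions say that the distribution is `useful' in the sense of van den Berg and Kesten~\cite{BK93}, and they hold for all continuous distributions. Under~\eqref{eq:A} geodesics exist, and $\mu(x):=\lim_{n}T(0,nx)/n$ extends to a norm on $\R^2$ with the symmetries of the lattice. The asymptotic shape is $\Wc^\mu:=\{x\in\R^2:\mu(x)\le1\}$.

\subsection{Regularity of the asymptotic shape}

\begin{thm}\label{thm:main}
The norm $\mu$ is differentiable on $\R^2\setminus\{0\}$, and there is $C<\infty$ such that
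$$
|\nabla\mu(x)-\nabla\mu(y)|\,\le\,C\,|x-y|^{1/32}\quad\text{for all unit vectors }x,y.
$$
In particular, $\partial\Wc^\mu$ is a curve of class $C^{1,1/32}$.
\end{thm}

Only the constant $C$ depends on the weight distribution. By~\cite{Ahl15}, the theorem also describes the advancing front on each cone-like subgraph of $\Z^2$ considered there. It has the following consequence, which shows that the shape is far from being a polygon.

\begin{cor}\label{cor:extreme}
The set of extreme points of $\Wc^\mu$ has Hausdorff dimension at least $1/32$.
\end{cor}

The exponent $1/32$ is an artefact of the proof. The expected exponent is $1$, and we do not reach it. Nor do we prove a lower bound on curvature, or treat dimensions above two.

\subsection{A rate of convergence for the growth seen from afar}

Damron and Hanson~\cite{DH14} constructed asymptotically linear Busemann functions, and Ahlberg and Hoffman~\cite{AH} showed, for continuous weights, that every infinite geodesic has one. Their methods are ergodic and give no rate. Theorem~\ref{thm:main} yields a polynomial rate, simultaneously for all distant targets.

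\begin{thm}\label{thm:busemann}
Let $\alpha>33/34$. Almost surely, for all $x\in\Z^2$ with $\|x\|$ large enough,
$$
\big|T(0,v)-T(x,v)-\nabla\mu(v)\cdot x\big|\,\le\,\|x\|^\alpha\quad\text{for every }v\in\Z^2\text{ with }\|v\|\ge\|x\|^2.
$$
Moreover, almost surely, $\nabla\mu(v_i)$ converges along every infinite geodesic $(v_i)_{i\ge0}$.
\end{thm}

Thus the Busemann function $x\mapsto\lim_i[T(0,v_i)-T(x,v_i)]$ of every infinite geodesic is within $\|x\|^\alpha$ of a linear functional, outside a random ball that does not depend on the geodesic.

\subsection{Geodesics and cylinder-shaped subgraphs}

As in~\cite{Ahl15}, let $\Cyl(v,r)$ be the subgraph induced by the points within distance $r$ of the line through $0$ and $v$. How large must $r$ be for $\Cyl(v,r)$ to contain a geodesic from $0$ to $v$? The predicted answer is $|v|^{2/3}$. Licea, Newman and Piza~\cite{LNP96} proved that the exponent is at least $1/3$, see also~\cite{DEP25}. Their larger bounds $1/2$ and $3/5$ concern differently defined exponents, in which the endpoints are not held fixed. To our knowledge $1/3$ has remained the best bound for prescribed endpoints in an arbitrary direction.

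\begin{thm}\label{thm:wander}
For every $\xi<17/50$,
$$
\lim_{|v|\to\infty}\Pr\big(\Cyl(v,|v|^\xi)\text{ contains a geodesic from }0\text{ to }v\big)=0.
$$
\end{thm}

\subsection{The method and its sources}

Cut the plane along a vertical line and slide the right half $s$ steps up or down, together with the target point. This preserves the law of the weights. For a suitable target, the mean changes in travel time caused by the two slides therefore nearly cancel. If the geodesic responds to a slide only within distance $m/2$ of the cut, then we may slide at every $m$th column and add up the effects. This tilts the geodesic by the slope $\pm s/m$, at a combined cost which is much smaller than linear in the slope. The main work is to show that the response is local whenever the shape comes close to having a corner. A competing path that keeps away from the geodesic is unlikely to have nearly the same weight, and one that runs beside it without touching it is too slow.

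Several ingredients are borrowed. The slides are a discrete substitute for the shears of~\cite{BD}. That a corner penalizes transverse motion is also the starting point in~\cite{OAI26}. Perturbing many weights slightly goes back to Wehr and Aizenman~\cite{WA90}, and we use a replacement scheme like that of Bates and Chatterjee~\cite{BC20}. Conditioning on the geodesic and applying Harris' inequality to exclude a nearby competitor is an idea of Dembin, Elboim and Peled~\cite{DEP24}. Hiding a weak signal along a randomly placed path, as in Section~\ref{sec:tube}, resembles the detection bounds of~\cite{ACHZ08}. The dyadic argument behind Theorem~\ref{thm:busemann} is Newman's~\cite{New95}, with smoothness in place of curvature.

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the $\ell^1$-norm. For a path or a set of edges, $|\cdot|$ is the number of edges. Travel times in an environment $\omega$ other than $\tau$ are denoted $T_\omega$. \emph{The} geodesic between two points is the first one in a fixed enumeration of paths. Constants $c,C$ depend only on the weight distribution, unless we say otherwise.

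There will be a large integer parameter $n$, and we set $\Lambda:=(\log n)^3$ and $Q:=[-n^2,n^2]^2$. We write $A\lesssim B$ if $A\le(\log n)^CB$ for large $n$. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$. The travel times that we consider have second moments polynomial in $n$, so events of negligible probability contribute negligibly to their means.

\subsection{Outline of the paper}

Section~\ref{sec:prel} collects known estimates and bounds the probability that a box can be avoided cheaply. Section~\ref{sec:tube} treats paths that spend much time in a thin tube. Section~\ref{sec:corner} describes geodesics in the presence of an approximate corner. Theorem~\ref{thm:main} and Corollary~\ref{cor:extreme} are proved in Section~\ref{sec:slide}, and Theorems~\ref{thm:busemann} and~\ref{thm:wander} in Section~\ref{sec:cons}.

\section{Preliminary observations}\label{sec:prel}

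Fix a small $\eta>0$ with $\Pr(\tau_e>b+2\eta)>0$, and call $e$ \emph{heavy} if $\tau_e>b+2\eta$. Let $q:=\Pr(\tau_e\le b+\eta)>0$. Besides the inequalities of Harris, Hoeffding and Talagrand, we use the following four results.

\begin{itemize}
\item[(K1)] \cite[Proposition~5.8]{Kes86} For any i.i.d.\ weights with $\Pr(\tau_e=0)<1/2$, the probability that some self-avoiding path from $0$ with at least $k$ edges has weight less than $ck$ is at most $Ce^{-ck}$.
\item[(K2)] \cite{Ale97} For $x\in\Z^2$ we have $\mu(x)\le\E[T(0,x)]\le\mu(x)+C\|x\|^{1/2}\log(1+\|x\|)$.
\item[(K3)] \cite{DHS14} For $x\neq0$ and $u\ge0$ we have $\Pr\big(|T(0,x)-\E[T(0,x)]|\ge u\|x\|^{1/2}\big)\le Ce^{-cu}$.
\item[(K4)] \cite{Jac23} There is $c_0>0$ such that, with probability at least $1-Ce^{-c\|x\|}$, every geodesic from $0$ to $x$ has at least $c_0\|x\|$ heavy edges.
\end{itemize}

Statement (K4) is the main theorem of~\cite{Jac23} for the pattern consisting of one heavy edge. If $\Pr(\tau_e=b)<1/2$, it follows already from (K1), applied to the indicators of heavy edges.

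Call an environment \emph{typical} if the following hold for all distinct lattice points $x,y\in Q$.
\begin{itemize}
\item[(T1)] $|T(x,y)-\mu(y-x)|\le\Lambda\|y-x\|^{1/2}$.
\item[(T2)] Every geodesic from $x$ to $y$ has at most $\Lambda\|y-x\|$ edges.
\item[(T3)] If $\|y-x\|\ge\Lambda$, every geodesic from $x$ to $y$ has at least $c_0\|y-x\|$ heavy edges.
\item[(T4)] All edges in $Q$ have weight at most $\Lambda$.
\end{itemize}
By (K1)--(K4), the exponential moment and a union bound, $\tau$ is typical outside an event of negligible probability. For (T2), combine (K1) with the bound $T(x,y)\le(\log n)^2\|y-x\|$, which fails with negligible probability.

\subsection{Sprinkling}

Let $B$ be a finite set of edges and $a\in(0,1/2]$. To \emph{sprinkle} $B$ at rate $a$ is to replace $\tau_e$ by $\min(\tau_e,\tau'_e)$ with probability $a$, independently for each $e\in B$, where $\tau'$ is an independent copy of $\tau$. With respect to the law of $\tau$, the sprinkled environment has density
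$$
Z_B=\prod_{e\in B}\big(1+a\phi(\tau_e)\big),\quad\text{where }\phi(u):=\Pr(\tau_e>u)+\Pr(\tau_e\ge u)-1.
$$
Note that $|\phi|\le1$ and $\E[\phi(\tau_e)]=0$.

\begin{lma}\label{lma:density}
If $\eps:=\Lambda a|B|^{1/2}\le1/10$, then the event $|Z_B-1|>3\eps$ has negligible probability, under the original law as well as the sprinkled one.
\end{lma}

\begin{proof}
The sum $a\sum_{e\in B}\phi(\tau_e)$ differs from $\log Z_B$ by at most $a^2|B|$. Under either law its mean lies in $[0,a^2|B|]$, and by Hoeffding's inequality it is within $\eps$ of its mean with probability at least $1-2e^{-\Lambda^2/2}$. In that case $|\log Z_B|\le2\eps$.
\end{proof}

\begin{prop}\label{prop:box}
Let $x,y\in\Z^2$ and $N,\zeta\ge1$, and let $B$ be a non-empty finite set of edges. Let $A$ be the event that some geodesic from $x$ to $y$ has at least $N$ heavy edges in $B$, while some path from $x$ to $y$ with no edge in $B$ has weight at most $T(x,y)+\zeta$. If $\eps:=\Lambda\zeta|B|^{1/2}/N$ is small enough, then, up to a negligible error,
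$$
\Pr(A)\,\le\,C\eps\,\Pr\big(\text{every geodesic from $x$ to $y$ has an edge in }B\big).
$$
\end{prop}

\begin{proof}
Let $G\ge0$ be the infimum of the weights of paths from $x$ to $y$ that avoid $B$, minus $T(x,y)$. Sprinkle $B$ at rate $a=C_1\zeta/N$, and let $G^*\ge G$ be the new value of $G$. Each heavy edge in $B$ is lowered by more than $\eta$ with probability at least $aq$. Hence, if $C_1$ is large enough, then on $A$ we have $G^*>\zeta$ with conditional probability at least $1/2$. Since $G\le\zeta$ on $A$, Lemma~\ref{lma:density} gives, up to a negligible error,
$$
\Pr(G>\zeta)+\tfrac12\Pr(A)\;\le\;\Pr(G^*>\zeta)\;\le\;(1+3C_1\eps)\,\Pr(G>\zeta).
$$
Finally, if $G>\zeta$, then every geodesic has an edge in $B$.
\end{proof}

\subsection{Slides and scales}

\emph{Column} $j$ is the set of vertices with first coordinate $j$. The \emph{level} $c(e)$ of an edge is the larger first coordinate of its two endpoints. Given $S:\Z\to\Z$, define the environment $\tau^S$ by
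$$
\tau^S_{e+S(c(e))\ebf_2}:=\tau_e.
$$
This permutes the weights, so $\tau^S$ has the same law as $\tau$.

In Sections~\ref{sec:tube}--\ref{sec:slide} all parameters are powers of one large even integer $R$:
\begin{center}
\begin{tabular}{ll@{\qquad}ll}
$\delta=R^{-20}$ & size of the corner, & $\theta=R^{-640}$ & change of slope,\\
$s=R^{31}$ & size of a slide, & $m=R^{671}$ & spacing of slides,\\
$w=R^{166}$ & height of a box, & $L=R^{270}$ & length of a box,\\
$a=R^{-335}$ & sprinkling rate in tubes, & $n=R^{1330}$ & total length.
\end{tabular}
\end{center}
Note that $\theta=s/m$, that $s(w/L)^{1/2}=R^{-21}$, and that $am=R^{336}=R^{1/2}m^{1/2}$.

\section{An estimate for thin tubes}\label{sec:tube}

A \emph{tube} is a finite set $\Nc$ of edges such that, for each $i$, the endpoints of its edges of level $i$ have their second coordinates in an interval of length $10w$. These intervals may vary arbitrarily with $i$. A tube has at most $30w$ edges of each level.

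We show that a nearly optimal path cannot collect many heavy edges in a given tube. To express this by a decreasing event, let $\chi(u):=\E[(u-\tau_e)_+]$ and
$$
\hat\tau_e:=\tau_e-a\,\chi(\tau_e)\,1_{\{e\in\Nc\}}.
$$
Then $\hat\tau_e$ is a non-negative increasing function of $\tau_e$, and $\hat\tau_e\le\tau_e-a\eta q$ for heavy $e\in\Nc$. Write $\hat T=T_{\hat\tau}$.

\begin{prop}\label{prop:tube}
Fix $c_1>0$. Uniformly in the tube $\Nc$ and in $x,y\in\Z^2$ with $\|y-x\|\le2m$, the following event has negligible probability: some self-avoiding path $\Gamma$ from $x$ to $y$ satisfies
\be\label{eq:fast}
|\Gamma|\le2\Lambda m\quad\text{and}\quad\hat T(\Gamma)\le\mu(y-x)-c_1am.
\ee
\end{prop}

\begin{proof}
We may assume that $x=0$. Let $\tau^*$ be obtained by sprinkling $\Nc$ at rate $a$. The main step is to prove that
\be\label{eq:gain}
\E[T(0,y)]-\E[T_{\tau^*}(0,y)]\,\lesssim\,am/R.
\ee
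We do so by moving pieces of the tube to random positions, which the geodesic is unable to find.

Let $\ell:=R^{503}$. Choose $U$ uniformly in $\{1,\ldots,\ell\}$, and choose $(\kappa_i)_{i\in\Z}$ uniformly in $\{1,\ldots,R\}$, all independently of each other and of the weights. Let $S$ equal $20w\kappa_i$ on the slab $J_i:=(U+i\ell,U+(i+1)\ell]$. Set $\omega:=\tau^S$ and $\omega^*:=(\tau^*)^S$. Given $U$ and $\kappa$, the environment $\omega$ is distributed as $\tau$, and $\omega^*$ is obtained from it by sprinkling the displaced tube $\Nc^S$.

Both $\tau^*$ and $\omega^*$ stochastically dominate an i.i.d.\ environment in which every edge is sprinkled at a small fixed rate, and to which (K1) applies. As for (T2), their geodesics from $0$ to $y$ therefore have at most $\Lambda m$ edges, outside an event of negligible probability.

Take the geodesic for $\tau^*$ and displace its edges according to $S$. A vertical gap of length at most $20Rw$ opens at each end, and wherever two consecutive edges have their levels in different slabs. For a given pair of consecutive edges this has probability at most $1/\ell$, since $U$ is independent of $\tau^*$. Filling the gaps by vertical segments and using (T4) for $\omega$, we get
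\be\label{eq:gain1}
\E[T_{\omega^*}(0,y)]-\E[T_{\tau^*}(0,y)]\,\lesssim\,Rw\,m/\ell\,=\,am/R.
\ee

Next, for a sprinkled edge $e$ and a Borel set $D$,
$$
\E\big[(\tau_e-\tau^*_e)1_{\{\tau^*_e\in D\}}\big]\;\le\;a\E[\tau_e]\,\Pr(\tau'_e\in D)\;\le\;2a\E[\tau_e]\,\Pr(\tau^*_e\in D).
$$
Thus $\E[\omega_e-\omega^*_e\,|\,\omega^*,U,\kappa]\le Ca1_{\{e\in\Nc^S\}}$. The geodesic $\Gamma^*$ for $\omega^*$ is a function of $\omega^*$, and evaluating its weight in $\omega$ gives
\be\label{eq:gain2}
\E[T(0,y)]-\E[T_{\omega^*}(0,y)]\,\le\,Ca\E\big|\Gamma^*\cap\Nc^S\big|.
\ee
The $R$ possible positions $B_{i,1},\ldots,B_{i,R}$ of the part of the tube in $J_i$ are disjoint, and each has at most $30w\ell$ edges. By Bayes' formula,
$$
\Pr(\kappa_i=k\,|\,\omega^*,U)=\frac{Z_{B_{i,k}}(\omega^*)}{Z_{B_{i,1}}(\omega^*)+\ldots+Z_{B_{i,R}}(\omega^*)}.
$$
Since $a^2w\ell=1/R$, Lemma~\ref{lma:density} applies. Outside an event of negligible probability, all these densities lie in $[1/2,2]$ for all slabs meeting $Q$. Each edge of $Q$ then belongs to $\Nc^S$ with conditional probability at most $4/R$. Hence $\E|\Gamma^*\cap\Nc^S|\lesssim m/R$, and~\eqref{eq:gain} follows from~\eqref{eq:gain1} and~\eqref{eq:gain2}.

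It remains to pass from means to probabilities. As $\hat\tau=\E[\tau^*|\tau]$ and travel times are concave in the weights, $\E[T_{\tau^*}(0,y)|\tau]\le\hat T(0,y)\le T(0,y)$. So $T(0,y)-\hat T(0,y)$ is non-negative with mean $\lesssim am/R$. Let $A$ be the event that (T4) holds and that every path from $0$ to $y$ with at most $2\Lambda m$ edges has $\hat T$-weight at least $\mu(y)-c_1am/2$. Markov's inequality and (T1) give $\Pr(A)\ge1/2$ for large $R$.

An environment in which some $\Gamma$ satisfies~\eqref{eq:fast} differs from each environment in $A$ on at least $c_1am/(2\Lambda)$ edges of $\Gamma$. Its convex distance to $A$ is therefore at least
$$
\frac{c_1am}{2\Lambda(2\Lambda m)^{1/2}}\,\ge\,R^{1/3}.
$$
Talagrand's inequality~\cite[Theorem~4.1.1]{Tal95} states that under a product measure the convex distance to $A$ is at least $u$ with probability at most $e^{-u^2/4}/\Pr(A)$. This completes the proof.
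\end{proof}

\section{Geodesics near an approximate corner}\label{sec:corner}

Let $f(t):=\mu(1,t)$, which is convex and Lipschitz, and let
$$
\Delta(t,u):=f(t+u)+f(t-u)-2f(t).
$$
In this section and the next we fix $t\in[-1,1]$ and suppose that
\be\label{eq:corner}
\Delta(t,\theta)\ge\delta\theta.
\ee
We shall reach a contradiction when $R$ is large. All estimates are uniform in $t$.

Choose linear functionals $\lambda_\pm\le\mu$ that agree with $\mu$ at $(1,t\pm\theta)$. Evaluating them at $(1,t)$ and using~\eqref{eq:corner} shows that $\lambda_+(\ebf_2)-\lambda_-(\ebf_2)\ge\delta$. Their difference vanishes at $(1,t^*)$ for some $t^*\in[t-\theta,t+\theta]$. With $\lambda:=(\lambda_++\lambda_-)/2$ and $\rho(x):=x_2-t^*x_1$ we obtain
\be\label{eq:penalty}
\mu(x)\,\ge\,\max\{\lambda_+(x),\lambda_-(x)\}\,\ge\,\lambda(x)+\tfrac\delta2|\rho(x)|\quad\text{for all }x\in\R^2.
\ee
Call $v=(n,y)\in\Z^2$ \emph{admissible} if $|y-tn|\le\theta n$. For such points $\mu(v)-\lambda(v)\le C\theta n$.

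For the rest of this section the environment is typical, and $g$ is a geodesic from $0$ to an admissible point $v$. By (T2) we have $|g|\lesssim n$. The \emph{rise} of a path from $x$ to $y$ is $|\rho(y-x)|$.

\begin{lma}\label{lma:rise}
Let $u>0$. Any family of edge-disjoint subpaths of $g$, each of rise at least $u$, has total rise $\lesssim n(R^{-620}+R^{40}/u)$.
\end{lma}

\begin{proof}
Suppose that there are $r\ge1$ subpaths, of total rise $\Sigma$. Their endpoints split $g$ into at most $2r+1$ geodesics. Applying (T1) and~\eqref{eq:penalty} to each, and then the Cauchy--Schwarz inequality, gives
$$
\lambda(v)+\tfrac\delta2\Sigma-\Lambda\big((2r+1)|g|\big)^{1/2}\;\le\;T(0,v)\;\le\;\mu(v)+\Lambda\|v\|^{1/2}.
$$
Since $r\le\Sigma/u$, we get $\delta\Sigma\lesssim\theta n+(n\Sigma/u)^{1/2}$. Hence $\Sigma\lesssim\theta n/\delta+n/(\delta^2u)$.
\end{proof}

We need some terminology to deal with backtracking. For $0<j<n$, the \emph{loop} of $g$ at $j$ is the subpath from its first to its last visit to column $j$, and $h_j\ge0$ is its number of edges. Edges before this loop have level at most $j$, and edges after it have level greater than $j$. Both endpoints of the loop move forward along $g$ as $j$ increases.

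A \emph{block} is an interval $I=[z,z+L]$ with $z\in L\Z$. We say that a vertex lies in an interval if its first coordinate does. The block $I$ is \emph{straight} for $g$ if $\rho$ varies by at most $w$ over the vertices of $g$ in $I$. For $i\in\Z$, the \emph{box} $B(I,i)$ consists of the edges with level in $(z,z+L]$ whose endpoints satisfy $iw\le\rho\le(i+2)w$. It has at most $CLw$ edges.

To each integer $j\in[m,n-m)$ we attach the two \emph{windows}
$$
W_j^-:=[j-m/4,\,j-m/8]\quad\text{and}\quad W_j^+:=[j+m/8,\,j+m/4].
$$
A window contains at least $m/(10L)$ blocks, and a block is contained in at most $m$ windows. Double counting gives:
\be\label{eq:count}
\parbox{0.82\textwidth}{if $r$ blocks are marked, then at most $100Lr$ values of $j$ have a window in which a tenth or more of the blocks are marked.}
\ee
Call $j$ \emph{regular} for $g$ if
\begin{itemize}
\item[(R1)] $h_{j-m/2}$, $h_j$ and $h_{j+m/2}$ are at most $s^2$;
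\item[(R2)] $\rho$ varies by at most $m$ on the part of $g$ between its first visits to the columns $j\pm m/2$;
\item[(R3)] in each of the two windows, at least nine tenths of the blocks are straight.
\end{itemize}
Under (R1) the three loops are too short to reach the windows. Consequently, all vertices of $g$ in $W_j^-$ come strictly between the loops at $j-m/2$ and $j$, and all those in $W_j^+$ come strictly between the loops at $j$ and $j+m/2$.

\begin{lma}\label{lma:regular}
The following hold.
\begin{itemize}
\item[(a)] $\sum_{0<j<n}h_j^{1/2}\,1_{\{h_j>s^2\}}\lesssim R^9n$.
\item[(b)] The number of $j\in[m,n-m)$ that are not regular for $g$ is $\lesssim R^{-22}n$.
\item[(c)] The number of boxes containing an edge of $g$ is $\lesssim n/L$.
\end{itemize}
\end{lma}

\begin{proof}
For $h\ge1$ let $V_h$ be the number of edges in the union of all loops with at least $h$ edges. From any finite family of intervals one can select a disjoint subfamily covering at least half of the union. The endpoints of a loop lie in one column, so by (T2) the loop at $j$ has rise at least $h_j/\Lambda$. Lemma~\ref{lma:rise} thus gives
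\be\label{eq:loops}
\#\{j:h_j\ge h\}\,\le\,V_h\,\lesssim\,n(R^{-620}+R^{40}/h).
\ee
In particular $\max_jh_j\lesssim R^{710}$. Summing $h^{1/2}V_h$ over dyadic values of $h$ between $s^2$ and this maximum gives $\lesssim n(R^{-265}+R^{40}/s)$, which proves (a).

By~\eqref{eq:loops}, (R1) fails for $\lesssim R^{-22}n$ values of $j$. For $j$ in a fixed class modulo $m$, the parts of $g$ in (R2) are edge-disjoint. By Lemma~\ref{lma:rise} with $u=m$, (R2) fails for $\lesssim R^{-620}n/m$ values in each class.

For (R3), consider the blocks $[z,z+L]\subset[0,n-L]$. The first visits to successive columns in $L\Z$ are at least $L$ steps apart, so at most $V_L/L\lesssim R^{-230}n/L$ of these blocks have $h_{z+L}\ge L$. In any other block, all vertices of $g$ lie between its first visits to the columns $z$ and $z+2L$. If such a block is not straight, that part of $g$ has a subpath of rise more than $w$. For blocks with $z/L$ of equal parity these subpaths are edge-disjoint. By Lemma~\ref{lma:rise} their number is $\lesssim R^{40}n/w^2=R^{-22}n/L$. Now~\eqref{eq:count} completes the proof of (b).

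For (c), cut $g$ into successive pieces, ending each piece as soon as it has $L$ edges or rise at least $w$. Each piece meets a bounded number of boxes. The number of pieces is $\lesssim|g|/L+R^{40}n/w^2\lesssim n/L$.
\end{proof}

\section{Regularity of the asymptotic shape}\label{sec:slide}

We continue to assume~\eqref{eq:corner}. Fix $k\in\{-s,s\}$ and a point $v$ such that $v$ and $v+k\ebf_2$ are admissible. Let $\gamma$ be the geodesic from $0$ to $v$, let $h_j$ be its loop lengths, and abbreviate $T=T(0,v)$.

\subsection{A single slide}

For $j\in[m,n-m)$, let $\tau^j:=\tau^S$ with $S=k1_{(j,\infty)}$. Let $\gamma^j$ be the geodesic from $0$ to $v+k\ebf_2$ in $\tau^j$, let $T^j$ be its weight, and let $h_j'$ be the length of its loop at $j$.

We turn $\gamma^j$ into a path $\pi^j$ from $0$ to $v$ in the original environment. Keep the part before the loop at $j$, translate the part after the loop by $-k\ebf_2$, and join the two by a $\tau$-geodesic. The two outer parts have the same edge weights in $\tau$ as they had in $\tau^j$. If $\tau$ and $\tau^j$ are typical, then (T1), applied to the loop and to its replacement, gives
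\be\label{eq:back}
T\;\le\;T(\pi^j)\;\le\;T^j+C\Lambda\big(s+(h_j')^{1/2}\big).
\ee
The same construction in the other direction gives
\be\label{eq:forth}
T^j\;\le\;T+C\Lambda\big(s+h_j^{1/2}\big).
\ee
If in addition $j$ is regular for $\gamma^j$, the joining geodesic has at most $\Lambda(s^2+s)$ edges and does not reach the windows. Then $\pi^j$ coincides with $\gamma^j$ in $W_j^-$, and with $\gamma^j-k\ebf_2$ in $W_j^+$.

Call $j$ \emph{good} if it is regular for both $\gamma$ and $\gamma^j$, and $\pi^j$ shares a vertex with $\gamma$ in each of the two windows. Otherwise call it \emph{bad}.

\begin{prop}\label{prop:good}
The expected number of bad $j\in[m,n-m)$ is $\lesssim R^{-21}n$.
\end{prop}

\begin{proof}
We may work on the event that $\tau$ and all $\tau^j$ are typical. The law of $\gamma^j$ does not depend on $j$. By Lemma~\ref{lma:regular}(b), the expected number of $j$ that fail to be regular for $\gamma$ or for $\gamma^j$ is therefore $\lesssim R^{-22}n$. We discard two further situations, and then show that all remaining $j$ are good.

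\medskip
\emph{Distant competitors.} Call a block $I$ \emph{contested} if for some box $B=B(I,i)$ the geodesic $\gamma$ has at least $c_0L$ heavy edges in $B$, while some path from $0$ to $v$ avoiding $B$ has weight at most $T+\Lambda^2s$. Sum Proposition~\ref{prop:box} over the boxes meeting $Q$, and use Lemma~\ref{lma:regular}(c). The expected number of contested blocks is then
$$
\lesssim\;\frac{s(Lw)^{1/2}}{L}\cdot\frac nL\;=\;R^{-21}\,\frac nL.
$$
By~\eqref{eq:count}, the expected number of $j$ having a window in which a tenth or more of the blocks are contested is $\lesssim R^{-21}n$.

\medskip
\emph{Nearby competitors.} Let $g$ be a deterministic self-avoiding path from $0$ to $v$. For each block $I=[z,z+L]\subset[0,n]$ that is straight for $g$, let $i(I)$ be the integer part of the minimum of $\rho/w$ over the vertices of $g$ in $I$. Let $\Nc(g)$ be the union, over these blocks, of the edges with level in $(z,z+L]$ whose endpoints satisfy
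$$
(i(I)-1)w\,\le\,\rho\,\le\,(i(I)+3)w.
$$
This is a tube. Define $\hat T$ using $\Nc(g)$, and put $c_1:=c_0\eta q/20$. Let $\Dc(g)$ be the event that, for some $x,y\in Q$ with $\|y-x\|\le2m$, a self-avoiding path from $x$ to $y$ that is edge-disjoint from $g$ satisfies~\eqref{eq:fast}. By Proposition~\ref{prop:tube}, $\Pr(\Dc(g))$ is negligible, uniformly in $g$.

The event $\Dc(g)$ depends only on the weights off $g$, and is decreasing in them. When the weights on $g$ are fixed, $\{\gamma=g\}$ is increasing in the weights off $g$. Harris' inequality gives
$$
\Pr\big(\{\gamma=g\}\cap\Dc(g)\big)\,\le\,\Pr(\gamma=g)\,\Pr\big(\Dc(g)\big).
$$
Summing over $g$, we see that $\Dc(\gamma)$ has negligible probability.

\medskip
\emph{The remaining columns are good.} Suppose that $\Dc(\gamma)$ fails, that $j$ is regular for $\gamma$ and $\gamma^j$, and that in both windows less than a tenth of the blocks are contested. By~\eqref{eq:back} and~\eqref{eq:forth} we have $T(\pi^j)\le T+\Lambda^2s$. Let $W$ be one of the windows. At least seven tenths of its blocks are uncontested and straight for both $\gamma$ and $\pi^j$. Let $I=[z,z+L]$ be one of them.

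The geodesic $\gamma$ has a subpath from column $z$ to column $z+L$ whose levels lie in $(z,z+L]$. This subpath lies in $B(I,i(I))$, and has at least $c_0L$ heavy edges by (T3). Since $I$ is uncontested, $\pi^j$ has an edge in this box. Since $I$ is straight for $\pi^j$, all edges of $\pi^j$ with level in $(z,z+L]$ belong to $\Nc(\gamma)$.

Let $\Gamma$ be a subpath of $\pi^j$ that crosses $W$ from left to right without leaving it, and let $x,y$ be its endpoints. It is a translate of a $\tau^j$-geodesic and has the same weights. By (R2) we have $\|y-x\|\le2m$, and hence $|\Gamma|\le2\Lambda m$. By (T3) for $\tau^j$, it has at least $c_0L$ heavy edges in each block of $W$, and so at least $7c_0m/100$ heavy edges in $\Nc(\gamma)$. By (T1) for $\tau^j$,
$$
\hat T(\Gamma)\;\le\;\mu(y-x)+\Lambda(2m)^{1/2}-\tfrac{7}{100}c_0\eta q\,am\;\le\;\mu(y-x)-c_1am.
$$
As $\Dc(\gamma)$ fails, $\Gamma$ shares an edge with $\gamma$. This holds for both windows, so $j$ is good.
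\end{proof}

\subsection{Many slides}

Let $\Jc$ be the set of integers in $[m,n-m)$ belonging to a given class modulo $m$. It has $M:=n/m-2$ elements. Let $S:=k\sum_{j\in\Jc}1_{(j,\infty)}$.

\begin{lma}\label{lma:many}
If $\tau$, $\tau^S$ and all $\tau^j$ are typical, then
$$
T_{\tau^S}(0,v+Mk\ebf_2)-T\;\le\;\sum_{j\in\Jc}(T^j-T)+C\Lambda\sum_{j\in\Jc\text{ bad}}\big(s+h_j^{1/2}+(h_j')^{1/2}\big).
$$
\end{lma}

\begin{proof}
For good $j$, choose common vertices $x_j\in W_j^-$ and $y_j\in W_j^+$ of $\gamma$ and $\pi^j$, and let $\Gamma_j$ be the part of $\gamma$ between them. For bad $j$, let $\Gamma_j$ be the loop of $\gamma$ at $j$. In both cases $\Gamma_j$ contains that loop. For good $j$, the path $\Gamma_j$ lies strictly between the loops at $j\pm m/2$, and is therefore disjoint from every other $\Gamma_{j'}$ with $j'\in\Jc$.

Remove all $\Gamma_j$ from $\gamma$. Each remaining stretch lies between the loops of two consecutive elements of $\Jc$, or before the first, or after the last. So $S$ is constant on its levels, and it is carried rigidly to a path of the same weight in $\tau^S$. We now fill the gaps between these paths.

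Consider the gap left by a good $j$. The part of $\gamma^j$ from $x_j$ to $y_j+k\ebf_2$ has its levels in $(j-m/2,j+m/2]$. On these levels $\tau^S$ is the translate of $\tau^j$ by $S(j)\ebf_2$, so a translate of this part fills the gap. The two other parts of $\gamma^j$ correspond to paths in $\tau$ from $0$ to $x_j$ and from $y_j$ to $v$. The filling thus has weight at most
$$
T^j-T(0,x_j)-T(y_j,v)\;=\;T(\Gamma_j)+T^j-T.
$$

Any other gap is left by a maximal union $\Gamma$ of overlapping loops, which belong to a run $\Jc'$ of consecutive bad elements of $\Jc$. The displacement across the gap is that of $\Gamma$ plus $|\Jc'|k\ebf_2$. By (T1) for $\tau$ and $\tau^S$, a $\tau^S$-geodesic fills it at a cost of at most
$$
T(\Gamma)+C\Lambda\big(|\Jc'|s+|\Gamma|^{1/2}\big)\;\le\;T(\Gamma)+C\Lambda\sum_{j\in\Jc'}\big(s+h_j^{1/2}\big).
$$
Adding up gives the stated bound with the first sum restricted to good $j$. By~\eqref{eq:back}, the terms with bad $j$ may be included at the stated price.
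\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Assume~\eqref{eq:corner}, and let $H(y):=\E[T(0,(n,y))]$. This function is Lipschitz with constant $\E[\tau_e]$. Its second differences of step $s$ at the points $\lfloor tn\rfloor+is$, for $1\le i\le R^{21}$, telescope to at most $Cs$. So there is $y$ with $|y-tn|\le R^{53}$ and
\be\label{eq:pigeon}
H(y+s)+H(y-s)-2H(y)\,\le\,CR^{10}.
\ee
Let $v=(n,y)$. We have $\E[T^j]=H(y+k)$ for every $j$, since slides preserve the law of the weights. Take expectations in Lemma~\ref{lma:many} and average over the $m$ choices of $\Jc$. In the error term, use $h^{1/2}\le s+h^{1/2}1_{\{h>s^2\}}$ together with Proposition~\ref{prop:good} and Lemma~\ref{lma:regular}(a). The latter bounds the expected contribution of the $h'_j$ too, as the law of $\gamma^j$ does not depend on $j$. We obtain, for $k=\pm s$,
$$
H(y+Mk)-H(y)-M\big[H(y+k)-H(y)\big]\;\lesssim\;\frac nm\big(sR^{-21}+R^9\big)\;\lesssim\;R^{669}.
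$$
Adding the two inequalities, and using~\eqref{eq:pigeon} and $M\le R^{659}$, gives
$$
H(y+Ms)+H(y-Ms)-2H(y)\,\lesssim\,R^{669}.
$$
Now $Ms=\theta n-2s$ and $n^{1/2}=R^{665}$. By (K2) and the Lipschitz continuity of $\mu$, it follows that $n\Delta(t,\theta)\lesssim R^{669}$. But~\eqref{eq:corner} says that $n\Delta(t,\theta)\ge R^{670}$, a contradiction for large $R$.

We have shown that $\Delta(t,R^{-640})<R^{-660}$ for all $t\in[-1,1]$ and all large even $R$. By convexity $\Delta(t,u)/u$ is non-decreasing in $u$, and it is bounded. Hence
$$
\Delta(t,u)\le Cu^{1+1/32}\quad\text{for all }t\in[-1,1]\text{ and }u>0.
$$
So the convex function $f$ is differentiable at every point of $[-1,1]$. For $-1\le t<t'\le1$ and $u=t'-t$, convexity gives
$$
0\;\le\;f'(t')-f'(t)\;\le\;\frac{f(t'+u)-f(t')}{u}-\frac{f(t)-f(t-u)}{u}\;=\;\frac{\Delta(t',u)+\Delta(t,u)}{u}\;\le\;Cu^{1/32}.
$$
Since $\mu(x)=x_1f(x_2/x_1)$ for $x_1>0$, the norm is differentiable at $(1,t)$ with gradient $(f(t)-tf'(t),f'(t))$. The theorem follows by homogeneity and lattice symmetry.
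\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:extreme}}]
The outer normal $\nabla\mu/|\nabla\mu|$ is $\frac1{32}$-H\"older on $\partial\Wc^\mu$. Every linear functional attains its maximum over $\Wc^\mu$ at an extreme point, so the normal maps the extreme points onto the unit circle. A $\frac1{32}$-H\"older map increases Hausdorff dimension by a factor of at most $32$.
\end{proof}

\section{Busemann functions and the wandering of geodesics}\label{sec:cons}

The scales of Sections~\ref{sec:tube}--\ref{sec:slide} are no longer in force. Let $\beta=1/32$. Theorem~\ref{thm:main}, together with the Lipschitz continuity of $\mu$ when $|y|>|z|/2$, gives
\be\label{eq:taylor}
\mu(z+y)\,\le\,\mu(z)+\nabla\mu(z)\cdot y+C|y|^{1+\beta}|z|^{-\beta}\quad\text{for all }y\text{ and all }z\neq0.
\ee
Let $\psi(k):=k^{1/2}(\log k)^3$. By (T1) and the Borel--Cantelli lemma, almost surely, for all large $k$,
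\be\label{eq:uniform}
|T(x,y)-\mu(y-x)|\le4\psi(k)\quad\text{whenever }\|x\|,\|y\|\le8k.
\ee

\begin{lma}\label{lma:slope}
Almost surely, the following holds for all large $k$. If $\|x\|\le k\le\|v-x\|$, and $z$ is a vertex with $\|z-x\|=k$ on a geodesic from $x$ to $v$, then
$$
|\nabla\mu(z-x)-\nabla\mu(v-x)|\,\le\,C\big(\psi(k)/k\big)^{1/33}.
$$
\end{lma}

\begin{proof}
Let $z_0=z$. As long as $2^ik\le\|v-x\|$, let $z_i$ be the first vertex after $z_{i-1}$ with $\|z_i-x\|=2^ik$. End the sequence with $v$. Consider two consecutive terms, and write $u=z_i-x$, $u'=z_{i+1}-x$ and $K=2^ik$. By~\eqref{eq:uniform},
$$
\mu(u)+\mu(u'-u)\,\le\,\mu(u')+C\psi(K).
$$
The vector $p=\nabla\mu(u')$ satisfies $p\cdot u'=\mu(u')$ and $p\cdot y\le\mu(y)$ for all $y$. It follows that $\mu(u)\le p\cdot u+C\psi(K)$. Combining this with $p\cdot(u+y)\le\mu(u+y)$ and~\eqref{eq:taylor} gives
$$
\big(p-\nabla\mu(u)\big)\cdot y\,\le\,C\psi(K)+C|y|^{1+\beta}K^{-\beta}.
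$$
Take $y$ in the direction of $p-\nabla\mu(u)$, with $|y|^{1+\beta}=\psi(K)K^\beta$. Then $|p-\nabla\mu(u)|\le C(\psi(K)/K)^{\beta/(1+\beta)}$. Since $\beta/(1+\beta)=1/33$, summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:busemann}}]
Let $k=\lceil\|x\|^{33/17}\rceil$, and let $z$ be a vertex with $\|z\|=k$ on a geodesic from $0$ to $v$. By~\eqref{eq:uniform},~\eqref{eq:taylor} and Lemma~\ref{lma:slope},
\begin{align*}
T(x,v)-T(0,v)\;&\le\;T(x,z)-T(0,z)\;\le\;\mu(z-x)-\mu(z)+8\psi(k)\\
&\le\;-\nabla\mu(v)\cdot x+C\|x\|\big(\psi(k)/k\big)^{1/33}+C\|x\|^{1+\beta}k^{-\beta}+8\psi(k).
\end{align*}
Each of the three error terms is at most $C\|x\|^{33/34}(\log\|x\|)^3$. The same argument for a geodesic from $x$ to $v$ bounds $T(0,v)-T(x,v)$ by $\nabla\mu(v-x)\cdot x$ plus the same error. As $\|v\|\ge\|x\|^2$, replacing $\nabla\mu(v-x)$ by $\nabla\mu(v)$ costs at most $C\|x\|^{1-\beta}$, which is smaller still. This proves the first claim.

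For an infinite geodesic $(v_i)$, Lemma~\ref{lma:slope} shows that $\nabla\mu(v_i-v_0)$ is a Cauchy sequence. By Theorem~\ref{thm:main}, $\nabla\mu(v_i)$ has the same limit.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:wander}}]
As in~\cite{LNP96}, we compare geodesics in parallel cylinders. We may assume that $\xi>0$ and, by symmetry, that $v=(n,tn)$ with $|t|\le1$. Choose $\alpha\in(33/34,1)$ with $\xi(\alpha+1/2)<1/2$. Let $\rho(x)=x_2-tx_1$ and $r=\lceil2n^\xi\rceil$. For $u\in\Z^2$, let $A_u$ be the event that some geodesic from $u$ to $v+u$ satisfies $|\rho-\rho(u)|\le r$ throughout. It suffices to prove that $\Pr(A_0)\to0$.

Suppose that $\Pr(A_0)\ge\eps>0$ along a sequence, and allow constants to depend on $\eps$. Let $K=\lceil2/\eps\rceil$. Bonferroni's inequality for the events $A_{3ri\ebf_2}$ with $1\le i\le K$, together with translation invariance, gives $u=3ri\ebf_2$ with $1\le i<K$ and
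\be\label{eq:both}
\Pr(A_0\cap A_u)\ge K^{-2}.
\ee

Let $d=\lfloor n^{3/4}\rfloor$, which is much larger than $\|u\|^2$. Apply Theorem~\ref{thm:busemann} around $0$ and around $v$. With probability tending to one, for all $z$ in column $d$ and all $z'$ in column $n-d$ with $|\rho(z)|,|\rho(z')|\le4Kr$,
\be\label{eq:ends}
\begin{aligned}
\big|T(0,z)-T(u,z)-\nabla\mu(v)\cdot u\big|\,&\le\,Cr^\alpha,\\
\big|T(z',v)-T(z',v+u)+\nabla\mu(v)\cdot u\big|\,&\le\,Cr^\alpha.
\end{aligned}
\ee
Here we used that $\nabla\mu(z)$ and $\nabla\mu(v-z')$ are within $C(r/d)^\beta\le Cr^{-\beta}$ of $\nabla\mu(v)$.

Suppose that~\eqref{eq:ends} holds, that $\tau$ is typical, and that geodesics $g_0$ and $g_u$ witness $A_0$ and $A_u$. Keep $g_0$ between its first visits to the columns $d$ and $n-d$, and join the ends by geodesics to $u$ and $v+u$. The linear terms in~\eqref{eq:ends} cancel, so $T(u,v+u)\le T(0,v)+Cr^\alpha$. In the same way, join the middle part of $g_u$ to $0$ and $v$. This gives a path $\pi$ from $0$ to $v$ with
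$$
T(\pi)\;\le\;T(u,v+u)+Cr^\alpha\;\le\;T(0,v)+Cr^\alpha.
$$

Let $B$ be the set of edges in $\{n/3\le x_1\le2n/3,\ |\rho|\le r\}$. The path $g_u$ avoids $B$, and by (T2) the two joining geodesics are too short to reach it. So $\pi$ avoids $B$, whereas $g_0$ has at least $c_0n/4$ heavy edges in $B$ by (T3). By Proposition~\ref{prop:box}, this has probability at most
$$
C\Lambda\,\frac{r^\alpha(nr)^{1/2}}{n}+o(1)\;\le\;C\Lambda\,n^{\xi(\alpha+1/2)-1/2}+o(1).
$$
The right-hand side tends to zero, contradicting~\eqref{eq:both}.
\end{proof}

\begin{thebibliography}{ACHZ08}
\small

\bibitem[ACHZ08]{ACHZ08} E.~Arias-Castro, E.~J.~Cand\`es, H.~Helgason and O.~Zeitouni. Searching for a trail of evidence in a maze. \emph{Ann. Statist.} 36, 2008.

\bibitem[AD13]{AD13} A.~Auffinger and M.~Damron. Differentiability at the edge of the percolation cone and related results in first-passage percolation. \emph{Probab. Theory Related Fields} 156, 2013.

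\bibitem[ADH17]{ADH17} A.~Auffinger, M.~Damron and J.~Hanson. \emph{50 years of first-passage percolation}. Amer. Math. Soc., 2017.

\bibitem[AH]{AH} D.~Ahlberg and C.~Hoffman. Random coalescing geodesics in first-passage percolation. arXiv:1609.02447.

\bibitem[Ahl15]{Ahl15} D.~Ahlberg. Convergence towards an asymptotic shape in first-passage percolation on cone-like subgraphs of the integer lattice. \emph{J. Theoret. Probab.} 28, 2015.

\bibitem[Ale97]{Ale97} K.~S.~Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 1997.

\bibitem[BC20]{BC20} E.~Bates and S.~Chatterjee. Fluctuation lower bounds in planar random growth models. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.

\bibitem[BD]{BD} Y.~Bakhtin and D.~Dow. Differentiability of limit shapes in continuous first passage percolation models. Preprint, 2024.

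\bibitem[BK93]{BK93} J.~van den Berg and H.~Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.

\bibitem[CD81]{CD81} J.~T.~Cox and R.~Durrett. Some limit theorems for percolation processes with necessary and sufficient conditions. \emph{Ann. Probab.} 9, 1981.

\bibitem[DEP24]{DEP24} B.~Dembin, D.~Elboim and R.~Peled. Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation. \emph{Geom. Funct. Anal.} 34, 2024.

\bibitem[DEP25]{DEP25} B.~Dembin, D.~Elboim and R.~Peled. On the influence of edges in first-passage percolation on $\Z^d$. \emph{Ann. Probab.} 53, 2025.

\bibitem[DH14]{DH14} M.~Damron and J.~Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. \emph{Comm. Math. Phys.} 325, 2014.

\bibitem[DHS14]{DHS14} M.~Damron, J.~Hanson and P.~Sosoe. Subdiffusive concentration in first-passage percolation. \emph{Electron. J. Probab.} 19, 2014.

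\bibitem[HM95]{HM95} O.~H\"aggstr\"om and R.~Meester. Asymptotic shapes for stationary first passage percolation. \emph{Ann. Probab.} 23, 1995.

\bibitem[HW65]{HW65} J.~M.~Hammersley and D.~J.~A.~Welsh. First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory. In \emph{Bernoulli, Bayes, Laplace Anniversary Volume}. Springer, 1965.

\bibitem[Jac23]{Jac23} A.~Jacquet. Geodesics in first-passage percolation cross any pattern. \emph{Electron. J. Probab.} 28, 2023.

\bibitem[JRS26a]{JRS26a} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

\bibitem[JRS26b]{JRS26b} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Geodesics with a common direction in the planar corner growth model. arXiv:2612.13572.

\bibitem[Kes86]{Kes86} H.~Kesten. Aspects of first passage percolation. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180. Springer, 1986.

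\bibitem[LNP96]{LNP96} C.~Licea, C.~M.~Newman and M.~S.~T.~Piza. Superdiffusivity in first-passage percolation. \emph{Probab. Theory Related Fields} 106, 1996.

\bibitem[New95]{New95} C.~M.~Newman. A surface view of first-passage percolation. In \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}. Birkh\"auser, 1995.

\bibitem[OAI26]{OAI26} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.

\bibitem[Tal95]{Tal95} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 81, 1995.

\bibitem[WA90]{WA90} J.~Wehr and M.~Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Statist. Phys.} 60, 1990.

\end{thebibliography}

\end{document}
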